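\documentclass[11pt]{article}

\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\swapnumbers
\theoremstyle{definition}
\newtheorem{para}{}[section]
\theoremstyle{plain}
\newtheorem{thm}[para]{Theorem}
\newtheorem{prop}[para]{Proposition}
\newtheorem{lem}[para]{Lemma}
\newtheorem{cor}[para]{Corollary}
\newtheorem*{theorem*}{Theorem}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\ctop}{c_{\mathrm{top}}}
\DeclareMathOperator{\Cat}{Cat}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{Subvarieties of small codimension in the moduli space of curves are of general type}
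\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M_g$ be the moduli space of smooth complex curves of genus $g$. We prove that every subvariety of $M_g$ of positive codimension at most $10^{-5}g$ is of general type. Apart from the value of the constant this is best possible. The theorem applies to all Brill--Noether loci whose Brill--Noether number lies between $-10^{-5}g$ and $-1$. Its proof rests on a slope inequality for families of curves which is valid outside a closed subset of large codimension.
\end{abstract}

\section{Introduction}

Let $M_g$ be the coarse moduli space of smooth complex curves of genus $g$. J.~Harris, D.~Mumford, and D.~Eisenbud showed in \cite{HM82} and \cite{EH87} that $M_g$ is of general type for $g\ge 24$, and G.~Farkas, D.~Jensen, and S.~Payne added the genera $22$ and $23$ in \cite{FJP}. We say that a subvariety $V\subseteq M_g$ is of general type if its smooth projective models are. In that case the general curve parametrized by $V$ cannot be written down with free parameters, and it is not a fiber of any non-isotrivial family over $\PP^1$.

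A subvariety through a very general point of a variety of general type is again of general type. This says nothing about the subvarieties which occur in the theory of curves, such as the loci of curves with a special linear series. Some of these are unirational in every genus, for instance the trigonal locus, which has codimension $g-4$. It is therefore natural to ask how small the codimension of a subvariety can be if it is not of general type.

For the moduli space $A_g$ of principally polarized abelian varieties this question was answered by R.~Weissauer, who proved in \cite{Wei86} that all subvarieties of codimension at most $g-13$ are of general type. After adding a level structure of large level, all subvarieties of $A_g$ and of $M_g$ are of general type (see \cite{Bru20}). We know of no published analogue of Weissauer's theorem for $M_g$ itself. One obstacle is that the known pluricanonical forms on $M_g$ come from a few special divisors, and a given subvariety may lie in all of them.

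\begin{para}\label{para:defect}{\it Slopes and the Petri defect.}
Put $k:=\lfloor g/2\rfloor+1$. A pencil of degree $k$ on a smooth curve $C$ of genus $g$ is a pair $(L,S)$, where $L$ is a line bundle of degree $k$ and $S\subseteq H^0(C,L)$ is a subspace of dimension two. Base points are allowed. We define the \emph{Petri defect} of $C$ by
\[
t(C):=\max_{(L,S)}\ \dim\ker\big(S\otimes H^0(C,\omega_C\otimes L^{-1})\longrightarrow H^0(C,\omega_C)\big),
\]
and we put $t(C):=0$ if there is no such pencil. The curves with $t(C)>t$ form a closed subset of $M_g$ of codimension greater than $t$ (cf.\ lemma \ref{lem:sard}).

For a non-isotrivial family of stable curves over a projective curve, with smooth general fiber, let $\lambda$ and $\delta$ be the degrees of the Hodge class and of the boundary class. One always has $\delta/\lambda\le 8+4/g$ (\cite{CH88}, \cite{Xia87}). If $g$ is odd and the general fiber has Petri defect zero, then $\delta/\lambda\le 6+12/(g+1)$ (\cite{HM82}, \cite{HM90}; see also \cite{Kon99}).
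\end{para}

\begin{para}{\it Main results.}
The following is proved as theorem \ref{thm:main}.
\begin{theorem*}
Let $V\subset M_g$ be an irreducible subvariety of codimension $r$ with $1\le r\le 10^{-5}g$. Then $V$ is of general type.
\end{theorem*}
Nothing is assumed about the singularities of $V$ or about its position. The trigonal locus shows that the range of $r$ has the right order of magnitude. We have not tried to optimize the constant. The main step is an extension of the last inequality of \ref{para:defect} to special curves (cf.\ corollary \ref{cor:slope}).
\begin{theorem*}
Consider a non-isotrivial family of stable curves of genus $g\ge4$ over a smooth projective curve. If its general fiber is smooth and has Petri defect at most $t$, then
\[
\frac{\delta}{\lambda}\le 6+\frac{192\,t+30}{g-1}.
\]
\end{theorem*}
The first theorem shows that every component of a Brill--Noether locus with Brill--Noether number between $-10^{-5}g$ and $-1$ is of general type, and that the corresponding Severi varieties are not unirational (cf.\ theorem \ref{thm:BN}). Under the Bombieri--Lang conjecture it confines the curves defined over a number field to a closed subset whose codimension is linear in $g$ (cf.\ theorem \ref{thm:lang}).
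\end{para}

\begin{para}{\it Outline.}
The proof is arranged around proposition \ref{prop:canonical}. It says that on a smooth projective model $\widetilde V$ of $V$ the class
\[
K_{\widetilde V}-\Big(13\lambda-2\delta-\frac{r}{g-1}\,\kappa+\text{contribution of automorphisms}\Big)
\]
is pseudo-effective, where $\kappa$ is the self-intersection of the relative dualizing sheaf. So we have to bound $\delta$ by a little more than $6\lambda$, and we have to control the last term.

Section 2 recalls the Harris--Mumford divisor of curves with a special pencil. The variety $V$ may lie in this divisor. In section 3 we show that the multiplicity of the divisor at a curve $C$ is at most $2t(C)$ times a Catalan number. In section 4 we differentiate its equation that many times. Each derivative costs only $\kappa/(g-1)$, and the slope inequality follows. Section 5 treats the automorphisms, section 6 contains the proof of the main theorem, and section 7 gives the applications. An intersection number used in section 3 is computed in the appendix.

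Several of the tools come from other work. Estimating the canonical class of a subvariety through positivity of a twisted tangent bundle is the method of L.~Ein and C.~Voisin (\cite{Ein88}, \cite{Voi96}). Differentiating a section to lower its multiplicity is familiar from Diophantine approximation and from \cite{EKL95}. Section 3 relies on the positivity of Picard bundles and of excess intersections, due to W.~Fulton and R.~Lazarsfeld (\cite{FL81}, \cite[Chapter 12]{Ful98}). Section 5 adds a quantitative estimate to the Reid--Tai analysis of \cite{HM82}.
\end{para}

\section{Background Material}

Our references for curves and their moduli are \cite{ACGH85} and \cite{ACG11}. For intersection theory we use \cite{Ful98}.

\begin{para}{\it Conventions.}
We work over $\CC$, varieties are irreducible, and $g\ge4$. We keep the notation
\[
k=\lfloor g/2\rfloor+1,\qquad \rho:=2k-g-2,\qquad \Cat(j):=\frac{(2j)!}{j!\,(j+1)!}.
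\]
Thus $\rho=-1$ for odd $g$ and $\rho=0$ for even $g$. Note that $\Cat(j+1)<4\Cat(j)$. For $\QQ$-divisor classes on a smooth projective variety, $A\succeq B$ means that $A-B$ is pseudo-effective. Multiplicities on a smooth stack are computed on \'etale charts.
\end{para}

\begin{para}\label{para:stack}{\it The moduli stack.}
Let $\pi:\Mb_{g,1}\to\Mb_g$ be the universal stable curve and $\omega$ its relative dualizing sheaf. Let $\lambda,\delta_0,\delta_1,\dots$ be the usual classes on the stack, and put
\[
\delta_+:=\sum_{i\ge1}\delta_i,\qquad \delta:=\delta_0+\delta_+,\qquad \kappa:=\pi_*\big(c_1(\omega)^2\big)=12\lambda-\delta.
\]
The classes $\omega$, $\kappa$, and $\lambda$ are nef (see \cite[Chapter XIV]{ACG11}). By Torelli's theorem $\lambda$ is big on every subvariety of $\overline M_g$ which meets $M_g$. We use the same letters for pullbacks of these classes.

The cotangent bundle $\Omega$ of $\Mb_g$ has $c_1(\Omega)=13\lambda-2\delta$. There is a natural map $\Omega\to\pi_*\omega^{\otimes2}$, which is an isomorphism over $\M_g$. At a stable curve $C_0$ we have an $\Aut(C_0)$-equivariant exact sequence
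\begin{equation}\label{eq:cotangent}
0\longrightarrow\bigoplus_q N_q\longrightarrow\Omega_{[C_0]}\longrightarrow\bigoplus_Y H^0\big(\widetilde Y,\omega_{\widetilde Y}^{\otimes2}(\Sigma_Y)\big)\longrightarrow0 .
\end{equation}
Here $q$ runs through the nodes, and $N_q$ is the tensor product of the cotangent lines of the two branches at $q$. Further, $Y$ runs through the irreducible components, $\widetilde Y$ is the normalization, and $\Sigma_Y$ is the preimage of the nodes. If $\widetilde Y$ has genus $h$, we write
\[
y(Y):=\deg\omega_{C_0}|_Y=2h-2+\#\Sigma_Y\ge1 .
\]
\end{para}

\begin{para}\label{para:pencils}{\it Pencils.}
Let $G^1_d(C)$ be the projective scheme of pencils of degree $d$ on a smooth curve $C$. Its tangent space at $(L,S)$ has dimension
\begin{equation}\label{eq:tangent}
2d-g-2+\dim\ker\big(S\otimes H^0(C,\omega_C\otimes L^{-1})\to H^0(C,\omega_C)\big)
\end{equation}
(see \cite[IV.4.1]{ACGH85}). The multiplication map in \eqref{eq:tangent} is called the Petri map. Let $f:\G\to\M_g$ be the proper morphism with fibers $G^1_k(C)$. By a theorem of E.~Arbarello and M.~Cornalba, $\G$ is smooth of pure dimension $3g-3+\rho$ (see \cite[XXI.6]{ACG11}). For even $g$ the degree of $f$ is Castelnuovo's number $\Cat(k-1)$.
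\end{para}

\begin{lem}\label{lem:sard}
The curves with $t(C)>t$ form a closed subset of $M_g$ of codimension greater than $t$. In particular, the general member of a subvariety of codimension $r$ has Petri defect at most $r$.
\end{lem}
\begin{proof}
The kernel of $df$ is the tangent space of the fiber. Since $\G$ is smooth of dimension $3g-3+\rho$, formula \eqref{eq:tangent} shows that the cokernel of $df$ has the same dimension as the kernel of the Petri map. Hence our set is the image of the closed set on which $\rk df<3g-3-t$. It is closed because $f$ is proper, and it has dimension less than $3g-3-t$ by generic smoothness.
\end{proof}

\begin{para}{\it The divisor of special pencils.}
In genus $2k-1$ the smooth curves with a pencil of degree $k$ form a prime divisor $D$. Harris and Mumford \cite{HM82} computed the class of its closure:
\begin{equation}\label{eq:HM}
[\overline D]=\frac{\Cat(k-2)}{k}\Big(6(k+1)\lambda-k\delta_0-\sum_{i=1}^{k-1}3i(2k-1-i)\delta_i\Big).
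\end{equation}
We define a divisor $\mathcal D$ on $\Mb_{g,1}$. If $g=2k-1$, we put $\mathcal D:=\pi^*\overline D$. If $g=2k-2$, we put $\mathcal D:=\phi^*\overline D$, where $\phi:\Mb_{g,1}\to\Mb_{g+1}$ attaches a fixed elliptic curve at the marked point.

For even $g$ we also need the projection $f_1:\G\times_{\M_g}\M_{g,1}\to\M_{g,1}$. On its source, let $\mathcal R$ be the divisor on which the Wronskian of the pencil vanishes at the marked point. Finally, put
\[
A:=\Big(6+\frac6k\Big)\lambda-\delta_0-\Big(6-\frac6k\Big)\delta_+ .
\]
\end{para}

\begin{lem}\label{lem:divisor}
The divisor $\mathcal D$ is well defined and effective. There is an effective $\QQ$-divisor $\mathcal B$, supported on the boundary, such that
\[
\mathcal D+\mathcal B\sim_\QQ\Cat(k-2)\,(\pi^*A+e\,\omega),
\]
where $e=0$ for odd $g$ and $e=6-6/k$ for even $g$. For odd $g$ we have $D\le f_*[\G]$. For even $g$ we have $\mathcal D=f_{1*}[\mathcal R]$ on $\M_{g,1}$.
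\end{lem}
\begin{proof}
For odd $g$ the claims follow from $3i(2k-1-i)\ge6(k-1)$, from $f(\G)=D$, and from $\dim\G=\dim D$.

Let $g$ be even, and suppose that $\phi(C,p)\in\overline D$ with $C$ smooth. Then $\phi(C,p)$ carries a crude limit pencil of degree $k$ (see \cite{EH86}). On the elliptic curve the smaller vanishing order at the node is at most $k-2$. So the aspect on $C$ contains a section vanishing twice at $p$, that is, $(C,p)\in f_1(\mathcal R)$. Since $\dim\mathcal R=3g-3$, the image of $\phi$ does not lie in $\overline D$, and $\mathcal D$ is defined.

The pullback of \eqref{eq:HM} is
\[
\frac{\Cat(k-2)}{k}\Big(6(k+1)\lambda-k\delta_0+3g\,\omega-\sum_{i=1}^{g-1}3(i+1)(g-i)\delta_i'\Big),
\]
where $\delta_i'$ is the boundary divisor with the marked point on the side of genus $i$. We have $\pi^*\delta_+=\sum_i\delta_i'$ and $3(i+1)(g-i)\ge3g=6(k-1)$. This gives the linear equivalence.

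The map $\mathcal R\to\G$ is finite and flat of degree $2g-2+2k=6k-6$. By a dimension count, the simply branched pencils without base points are dense in $\G$. These form an irreducible family by the theorem of L\"uroth and Clebsch (see \cite{Ful69}). In Clebsch's normal form, consecutive transpositions are equal or overlap, so the cube of every elementary braid fixes it. Hence the monodromy is transitive on the branch points, and $\mathcal R$ is irreducible. On $\M_{g,1}$ the divisors $\mathcal D$ and $f_{1*}[\mathcal R]$ are therefore multiples of the same prime divisor. Their degrees on a general fiber of $\pi$ are
\[
\frac{\Cat(k-2)}{k}\,3g(2g-2)\qquad\text{and}\qquad(6k-6)\Cat(k-1).
\]
Both numbers equal $6(2k-2)!/(k!\,(k-2)!)$, so the divisors agree.
\end{proof}

\begin{para}\label{para:segre}{\it Segre classes and nef bundles.}
We write $s(Z_0,Z)$ for the Segre class of a closed subscheme $Z_0\subset Z$, and $\int$ for the degree of the zero-dimensional part of a class. We use three known facts.
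\begin{enumerate}
\item[(i)] If $Z$ is smooth along $Z_0$, then $c(T_Z)\cap s(Z_0,Z)$ depends only on the scheme $Z_0$ (\cite[Example 4.2.6]{Ful98}).
\item[(ii)] Let $h:Z\to U$ be proper, with $U$ smooth and $Z$ of pure dimension $\dim U-1$. If the fiber $h^{-1}(u)$ is nowhere dense, then $\mult_u h_*[Z]=\int s(h^{-1}(u),Z)$ (\cite[\S\S4.2--4.3]{Ful98}).
\item[(iii)] The top Chern class of a nef vector bundle of rank $N$ on a projective variety of dimension $N$ has non-negative degree (\cite[Theorem 8.2.1]{Laz04}).
\end{enumerate}
\end{para}

\section{Multiplicities of the divisor of special pencils}

In this section we fix a smooth curve $C$ and bound the multiplicity of $\mathcal D$ at $(C,p)$ for a general point $p\in C$. We write $G:=G^1_k(C)$. Until proposition \ref{prop:mult} we assume that $t:=t(C)\ge1$, and we put $n:=2t$. By \eqref{eq:tangent} we have $\dim G\le\rho+t$. The plan is to cut out $G$ by only $2n$ equations in a space which is smooth along $G$.

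\begin{lem}\label{lem:points}
There is a reduced divisor $\Gamma=p_1+\dots+p_n$ on $C$ such that the Petri map of $(L(\Gamma),S)$ is injective for every $(L,S)\in G$.
\end{lem}
\begin{proof}
The kernel of this Petri map consists of the elements $\xi$ of the kernel for $(L,S)$ which vanish at $p_1,\dots,p_n$ as sections of $S\otimes\omega_C\otimes L^{-1}$. The triples $(L,S,[\xi])$ with $\xi\ne0$ form a family of dimension at most $(\rho+t)+(t-1)<n$. Each $\xi$ has finitely many zeros. So a general point of $C^n$ has the required property.
\end{proof}

\begin{para}\label{para:grass}{\it A Grassmann bundle.}
Choose a reduced divisor $\Gamma'$ of degree $n'\ge1$, disjoint from $\Gamma$, such that $d:=k+n+n'\ge2g$. Let $\mathcal L$ be a Poincar\'e bundle on $C\times\Pic^d(C)$ which is trivial over one point of $C$, and let $\mathcal F$ be its direct image on $\Pic^d(C)$. The dual $\mathcal F^\vee$ is ample (\cite{FL81}, \cite[VII.2]{ACGH85}). Let $P$ be the Grassmann bundle of two-dimensional subspaces of $\mathcal F$, with tautological bundle $\mathcal S$. Then $\mathcal S^\vee$ is nef, and we put $\sigma_i:=c_i(\mathcal S^\vee)$.

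For $x\in C$ the line bundle $\mathcal L_x$ is algebraically trivial. So $\mathcal S^\vee\otimes\mathcal L_x$ is nef, and its Chern classes may be replaced by $\sigma_1,\sigma_2$ in intersection numbers. It has a section given by evaluation at $x$. The zero scheme in $P$ of the section of $\bigoplus_{x\in\Gamma'}\mathcal S^\vee\otimes\mathcal L_x$ is $H:=G^1_{k+n}(C)$. Inside $H$, the scheme $G$ is the zero scheme of the section of
\[
\T:=\bigoplus_{i=1}^n\mathcal S^\vee\otimes\mathcal L_{p_i}.
\]
Every component of $H$ has dimension at least $\dim P-2n'=\rho+2n$. By lemma \ref{lem:points} and \eqref{eq:tangent}, the scheme $H$ is smooth of this dimension along $G$.
\end{para}

\begin{lem}\label{lem:segre}
For a general point $p\in C$ we have
\[
\mult_{(C,p)}\mathcal D\le\int\sigma_1^{\rho+1}\,c(\T)\cap s(G,H).
\]
\end{lem}
\begin{proof}
We work over an \'etale neighborhood $(U,u)$ of $[C]$ on which the points $p_i$ extend to disjoint sections of the universal curve $\mathcal C\to U$. Let $\mathcal H\to U$ be the relative scheme of pencils of degree $k+n$. Locally it is cut out by $2n'$ equations in a scheme smooth over $U$, and its fiber $H$ is smooth of the expected dimension along $G$. Hence $\mathcal H\to U$ is smooth along $G$.

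The smooth scheme $\G$ is the zero scheme in $\mathcal H$ of a section of a bundle extending $\T$, and it has codimension $2n=\rk\T$ along $G$. So its normal bundle restricts to $\T$ on $G$. As $T_U$ is trivial on $G$, we get $c(T_\G)\,c(\T)=c(T_H)$ on $G$. Now \ref{para:segre}\,(i) yields
\begin{equation}\label{eq:segre}
s(G,\G)=c(\T)\cap s(G,H).
\end{equation}
For odd $g$, lemma \ref{lem:divisor} and \ref{para:segre}\,(ii) give $\mult_{(C,p)}\mathcal D=\mult_uD\le\int s(G,\G)$, which is the claim.

Let $g$ be even, and put $\mathcal Z:=\G\times_U\mathcal C$. The fiber of $f_1$ over $(u,p)$ is $G$. Its normal cone in $\mathcal Z$ is the product of its normal cone in $\G$ with a line, so $s(G,\mathcal Z)=s(G,\G)$. The components of this cone lie over finitely many subvarieties of $G$, which do not depend on $p$. Choose a pencil in each of them, and let $p$ avoid the zeros of the Wronskians of these pencils. Then the pullback of $\mathcal R$ to the blow-up of $\mathcal Z$ along $G$ contains no component of the exceptional divisor. It is therefore the strict transform of $\mathcal R$, and
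\[
s(G\cap\mathcal R,\mathcal R)=c_1(\mathcal O(\mathcal R))\cap s(G,\G).
\]
On $G$ we have $\mathcal O(\mathcal R)\cong\det\mathcal S^\vee\otimes\mathcal L_p^{\otimes2}$, which is numerically equivalent to $\sigma_1$. The claim follows from lemma \ref{lem:divisor}, \ref{para:segre}\,(ii), and \eqref{eq:segre}.
\end{proof}

\begin{lem}\label{lem:bezout}
Let $Z$ be a reduced projective scheme of pure dimension. Let $\mathcal V$ and $\mathcal V'$ be nef vector bundles on $Z$, and put $N:=\rk\mathcal V$. Suppose that $Z_0$ is the zero scheme of a section of $\mathcal V$ and is nowhere dense.
\begin{enumerate}
\item[\rm(a)] If $\dim Z=N-1+\rk\mathcal V'$, then
\[
\int\ctop(\mathcal V')\,c(\mathcal V)\cap s(Z_0,Z)\le\int_Z\ctop(\mathcal V')\,c_{N-1}(\mathcal V).
\]
\item[\rm(b)] Let $Z$ be smooth of dimension $N+\rk\mathcal V'$, and let $Z_1$ be a union of generically reduced components of $Z_0$ of codimension $N$. Then
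\[
\int_{Z_1}\ctop(\mathcal V')\le\int_Z\ctop(\mathcal V')\,c_N(\mathcal V).
\]
\end{enumerate}
\end{lem}
\begin{proof}
Let $\beta:\widetilde Z\to Z$ be the blow-up along $Z_0$, with exceptional divisor $\mathcal E$. The section makes $\mathcal O(\mathcal E)$ a subbundle of $\beta^*\mathcal V$. The quotient $Q$ is nef of rank $N-1$, and $\beta^*c(\mathcal V)=(1+\mathcal E)\,c(Q)$. Since $s(Z_0,Z)=\beta_*\big((1+\mathcal E)^{-1}\cap[\mathcal E]\big)$, we have
\[
c(\mathcal V)\cap s(Z_0,Z)=\beta_*\big(c(Q)\cap[\mathcal E]\big).
\]
In (a) we use $\beta^*c_{N-1}(\mathcal V)=c_{N-1}(Q)+\mathcal E\,c_{N-2}(Q)$. It shows that the right-hand side exceeds the left-hand side by $\int_{\widetilde Z}\ctop(Q\oplus\beta^*\mathcal V')$, which is non-negative by \ref{para:segre}\,(iii).

In (b) the right-hand side equals $\int_{\mathcal E}\ctop(Q\oplus\beta^*\mathcal V')$. Each component of $\mathcal E$ contributes a non-negative amount. Over a dense open subset of $Z_1$ the divisor $\mathcal E$ is the bundle of lines in $\mathcal V$, and $c_{N-1}(Q)$ has degree one on its fibers. So the components of $\mathcal E$ dominating a component of $Z_1$ contribute the left-hand side.
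\end{proof}

\begin{prop}\label{prop:mult}
For every smooth curve $C$ and a general point $p\in C$ we have
\[
\mult_{(C,p)}\mathcal D\le2\,t(C)\Cat(k)\le32\,t(C)\Cat(k-2).
\]
\end{prop}
\begin{proof}
If $t(C)=0$, then $G$ is empty for odd $g$ and finite for even $g$. By lemma \ref{lem:divisor}, the point $(C,p)$ then does not lie on $\mathcal D$.

Let $t(C)\ge1$, and let $H'$ be the reduced union of the components of $H$ which meet $G$. It has pure dimension $\rho+2n>\dim G$, and it agrees with $H$ near $G$. We apply lemma \ref{lem:segre}, then lemma \ref{lem:bezout}\,(a) on $H'$, and then lemma \ref{lem:bezout}\,(b) on $P$. Each time $\mathcal V'$ is a direct sum of copies of $\det\mathcal S^\vee$ and $\mathcal S^\vee$. This gives
\[
\mult_{(C,p)}\mathcal D\le\int_{H'}\sigma_1^{\rho+1}c_{2n-1}(\T)
=n\int_{H'}\sigma_1^{\rho+2}\sigma_2^{n-1}
\le n\int_P\sigma_1^{\rho+2}\sigma_2^{n+n'-1}.
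\]
The last integral equals $\Cat(k)$ by lemma \ref{lem:catalan} in the appendix.
\end{proof}

\section{The slope inequality}

We now turn the bound on multiplicities into an inequality between divisor classes. The first lemma will be used again in section 6.

\begin{para}\label{para:average}{\it Average orders.}
Let $X\to T$ be a family of stable curves of genus $g$ over a smooth projective variety, with smooth general fiber. Let $X^N$ be its $N$-th fiber power over $T$. This is a normal variety, flat over $T$ with reduced fibers. We write $\omega_j$ for the pullback of $\omega$ from the $j$-th factor.

Let $\mathcal A$ be a line bundle on $T$. Let $s$ be a non-zero rational section of $\mathcal A\otimes\omega_1^{e_1}\otimes\dots\otimes\omega_N^{e_N}$ which has no poles on the generic fiber. For a prime divisor $E\subset T$ we define
\[
o_E(s):=\sum_{(Y_1,\dots,Y_N)}\ \prod_{j=1}^N\frac{y(Y_j)}{2g-2}\cdot\ord_{Y_1\times\dots\times Y_N}(s),
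\]
where each $Y_j$ runs through the components of the geometric generic fiber of $X$ over $E$. The weights in this sum add up to one.
\end{para}

\begin{lem}\label{lem:average}
With the above notation we have
\[
\mathcal A+\frac{e_1+\dots+e_N}{2g-2}\,\kappa\ \succeq\ \sum_Eo_E(s)\,E .
\]
\end{lem}
\begin{proof}
Write $\operatorname{div}(s)=Z_{\rm h}+Z_{\rm v}$, where $Z_{\rm h}$ consists of the components which dominate $T$. Intersect with $\omega_1\cdots\omega_N$, push forward to $T$, and divide by $(2g-2)^N$. By the projection formula, $\operatorname{div}(s)$ gives the left-hand side. By flatness every component of $Z_{\rm v}$ lies over a divisor of $T$, and $Z_{\rm v}$ gives the right-hand side. The divisor $Z_{\rm h}$ is effective and the $\omega_j$ are nef, so $Z_{\rm h}$ gives a pseudo-effective class.
\end{proof}

\begin{thm}\label{thm:slope}
Let $X\to T$ be a family of stable curves of genus $g\ge4$ over a smooth projective variety. If its general fiber is smooth and has Petri defect at most $t$, then
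\[
\Big(6+\frac6k\Big)\lambda+\frac{32\,t+3}{g-1}\,\kappa\ \succeq\ \delta_0+\Big(6-\frac6k\Big)\delta_+ .
\]
\end{thm}
\begin{proof}
Let $q$ be a sufficiently divisible positive integer, and put $b:=q\Cat(k-2)$. By lemma \ref{lem:divisor}, the divisor $q(\mathcal D+\mathcal B)$ defines a section $s$ of the vector bundle
\[
\mathcal K:=\mathcal O(bA)\otimes\pi_*\omega^{\otimes be}
\]
on $\Mb_g$. Let $\varphi:T\to\Mb_g$ be the classifying map, and let $\mu$ be the order of $s$ at a general point $[C]$ of $\varphi(T)$. Then $q\mathcal D$ has multiplicity at least $\mu$ at every point $(C,p)$. So proposition \ref{prop:mult} gives $\mu\le32\,tb$.

The pullback to $T$ of the jet of $s$ of order $\mu-1$ vanishes. Hence the jet of order $\mu$ pulls back to a non-zero section of $\varphi^*(\operatorname{Sym}^\mu\Omega\otimes\mathcal K)$. We embed the symmetric power into the tensor power and apply the map $\Omega\to\pi_*\omega^{\otimes2}$, which is an isomorphism at the generic point of $T$. The result is a non-zero regular section of
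\[
\mathcal O(bA)\otimes\omega_1^2\otimes\dots\otimes\omega_\mu^2\otimes\omega_{\mu+1}^{be}
\]
on $X^{\mu+1}$. Its average orders are non-negative, so lemma \ref{lem:average} gives
\[
bA+\frac{2\mu+be}{2g-2}\,\kappa\succeq0 .
\]
Since $\mu\le32\,tb$, $e\le6$, and $\kappa$ is nef, the theorem follows.
\end{proof}

\begin{cor}\label{cor:slope}
If in addition $T$ is a curve and the family is not isotrivial, then
\[
\frac{\deg\delta}{\deg\lambda}\le6+\frac{192\,t+30}{g-1}.
\]
\end{cor}
\begin{proof}
We may assume that $\deg\delta\ge6\deg\lambda$, so that $\deg\kappa\le6\deg\lambda$. Now use theorem \ref{thm:slope} together with $6/k\le12/(g-1)$ and $6-6/k\ge1$.
\end{proof}

\section{Contribution of automorphisms}

In this section $V\subset M_g$ is a subvariety of codimension $r$ with $1\le r<g-2$, and $\widetilde V$ is a projective resolution of its closure in $\overline M_g$. The curves with a non-trivial automorphism have codimension $g-2$ in $M_g$. So there is a family of curves over a dense open subset of $\widetilde V$. Along some divisors it acquires stable reduction only after a ramified base change, and we have to measure the effect of these divisors.

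\begin{para}\label{para:local}{\it Local invariants.}
Let $E\subset\widetilde V$ be a prime divisor. Near a general point of $E$ choose a polydisc with coordinates $(u,x_2,\dots,x_{\dim V})$ in which $E=\{u=0\}$. We may assume that the points with $u\ne0$ correspond to smooth curves without automorphisms.

Let $C_0$ be the stable curve at the origin. Near $[C_0]$ the space $\overline M_g$ is the quotient of the deformation space of $C_0$ by $\Aut(C_0)$. The monodromy around $E$ is an element $\gamma\in\Aut(C_0)$, whose order we call $m$. After the substitution $u=z^m$ the map to $\overline M_g$ lifts to the deformation space. So we obtain a stable family over the $z$-polydisc. The deck transformation $z\mapsto\zeta z$, where $\zeta=e^{2\pi i/m}$, acts on this family and induces $\gamma$ on $C_0$. We denote it by $\gamma$ as well.

Let $\Lambda$ be the pullback of $\Omega$ to the $z$-polydisc. Near the origin it has a frame $\eta_1,\dots,\eta_{3g-3}$ with $\gamma^*\eta_i=\zeta^{a_i}\eta_i$ and $0\le a_i<m$. We call a component of $C_0$ \emph{fixed} if $\gamma$ is the identity on it, and \emph{moved} otherwise. We put
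\[
a_E:=\sum_i\frac{a_i}{m},\qquad y_E:=\sum_{Y\text{ moved}}y(Y).
\]
At a node $q$ the smoothing parameter is $z^{j_q}$ times a unit, with $j_q\ge1$. The coefficient of $E$ in the effective $\QQ$-divisor $\delta$ is therefore $v_E:=\sum_qj_q/m$. We write $v'_E$ for its coefficient in $\delta_1$. If $\gamma$ fixes $q$, then it acts on $N_q$ by $\zeta^{j_q}$. Consequently,
\begin{equation}\label{eq:node}
\text{if $\gamma$ fixes $q$ and $\gamma^l$ acts trivially on $N_q$, then }\ j_q/m\ge1/l .
\end{equation}
Finally, let $\Theta$ be the sum of the finitely many prime divisors with $m>1$. For all others we have $a_E=y_E=0$.
\end{para}

\begin{para}{\it A sheaf of quadratic differentials.}
Let $W$ be the space of regular quadratic differentials on the generic curve over the function field $\CC(V)$. Restriction of one-forms from $M_g$ to $V$ is a surjection $W\to\Omega^1_{\CC(V)/\CC}$, whose kernel has dimension $r$. Let $\mathcal W$ be the reflexive sheaf on $\widetilde V$ with generic fiber $W$ whose stalk at each $E$ consists of the $w\in W$ with $z^{m-1}w\in\Lambda$.
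\end{para}

\begin{lem}\label{lem:W}
The sheaf $\mathcal W$ has the following properties.
\begin{enumerate}
\item[\rm(a)] $c_1(\mathcal W)=13\lambda-2\delta+\sum_Ea_EE$.
\item[\rm(b)] In codimension one, restriction of forms maps $\mathcal W$ into $\Omega^1_{\widetilde V}(\log\Theta)$.
\item[\rm(c)] Normalize orders so that $u$ has order one. Then a local section of $\mathcal W$ at $E$ has order greater than $-1$ along every component of the fiber over $E$, and non-negative order along every fixed component.
\end{enumerate}
\end{lem}
\begin{proof}
The invariant sections $w_i:=z^{-a_i}\eta_i$ form a local frame of $\mathcal W$. This proves (a).

The image of $\eta_i$ is a holomorphic one-form on the $z$-polydisc on which $\gamma$ acts by $\zeta^{a_i}$. Such a form can be written as
\[
z^{a_i}\Big(h_1\frac{du}{u}+\sum_{j\ge2}h_j\,dx_j\Big)
\]
with functions $h_j$ holomorphic in $(u,x)$. So the image of $w_i$ has at most a logarithmic pole along $E$. If $m=1$, then $w_i=\eta_i$ and the image is holomorphic. This proves (b).

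Let $w$ be a local section of $\mathcal W$. Then $z^{m-1}w$ is a regular section of $\omega^{\otimes2}$, which gives the first part of (c). Along a fixed component, write $w=z^jw_0$ with $w_0$ generically regular and non-zero. There $\gamma$ acts trivially on the restriction of $\omega^{\otimes2}$. Since $w$ is invariant, $m$ divides $j$. As $j>-m$, we get $j\ge0$.
\end{proof}

\begin{lem}\label{lem:age}
Let $E$ be a component of $\Theta$. Then $y_E\le82\,a_E+96\,v_E$. If moreover $g>131$ and $a_E<2$, then $v_E\ge1/30$.
\end{lem}
\begin{proof}
Put
\[
\Delta:=3g-3-\re\tr\big(\gamma\mid\Omega_{[C_0]}\big)=\sum_i\Big(1-\cos\frac{2\pi a_i}{m}\Big)\le2\pi a_E .
\]
By \eqref{eq:cotangent}, the number $\Delta$ is a sum of non-negative contributions of the nodes and of the components. A node which is not fixed by $\gamma$ contributes $1$.

We claim that a moved component $Y$ contributes at least $y(Y)-2$. Let $h$ be the genus of $\widetilde Y$. The summand of $Y$ in \eqref{eq:cotangent} has dimension $y(Y)+h-1$. If $\gamma Y\ne Y$, this dimension is the contribution. If $\gamma Y=Y$, we use the holomorphic Lefschetz formula, noting that $H^1(\widetilde Y,\omega_{\widetilde Y}^{\otimes2}(\Sigma_Y))=0$. A fixed point at which $\gamma$ acts on the cotangent line by $\xi$ adds $\xi/(1-\xi)$ to the trace if it lies in $\Sigma_Y$, and $\xi^2/(1-\xi)$ otherwise. The real parts of these numbers are $-\frac12$ and $-\frac12-\re\xi$, so both are at most $\frac12$. There are at most $2h+2$ fixed points. Hence the real part of the trace is at most $h+1$, and the claim follows.

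Call a moved component \emph{large} if $y(Y)\ge3$, and \emph{small} otherwise. Let $y'$ be the sum of $y(Y)$ over the large components, and let $\nu$ be the number of nodes not fixed by $\gamma$. We have shown that
\[
\Delta\ge y'/3+\nu .
\]
On each small component choose a node. The chosen nodes are of three kinds.
\begin{enumerate}
\item[(i)] The other branch lies on a large component. A large component has at most $y(Y)+2\le\frac53y(Y)$ branches. So there are at most $\frac53y'$ such nodes, and each is chosen once.
\item[(ii)] The node is not fixed by $\gamma$. There are $\nu$ such nodes, and each is chosen at most twice.
\item[(iii)] The node is fixed by $\gamma$, and each branch lies on a small or fixed component. Then $\gamma^2$ fixes both branches. A small component has $(h,\#\Sigma_Y)$ equal to $(0,3)$, $(0,4)$, $(1,1)$, or $(1,2)$. An automorphism of $(\widetilde Y,\Sigma_Y)$ which fixes a point of $\Sigma_Y$ therefore has order dividing $12$. So $\gamma^{24}$ acts trivially on $N_q$. By \eqref{eq:node} there are at most $24v_E$ such nodes, and each is chosen at most twice.
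\end{enumerate}
Thus there are at most $\frac53y'+2\nu+48v_E$ small components, and
\[
y_E\le\tfrac{13}{3}y'+4\nu+96v_E\le13\Delta+96v_E\le82a_E+96v_E .
\]

Now let $g>131$ and $a_E<2$. We may assume that $v_E<1$. Then $y_E<260<2g-2$, so there is a fixed component. As $\gamma\ne1$, some node $q$ joins a fixed component to a moved component $Y$. The automorphism $\gamma$ fixes both branches at $q$, and so $\gamma Y=Y$. From $y(Y)\le\Delta+2<4\pi+2$ we get $y(Y)\le14$, hence $h\le7$. The order of $\gamma$ on $Y$ is at most $4h+2\le30$ for $h\ge2$, by Wiman's bound. It is at most $6$ for $h=1$, and at most $\#\Sigma_Y\le16$ for $h=0$. Now \eqref{eq:node} gives $v_E\ge1/30$.
\end{proof}

\begin{prop}\label{prop:aut}
Let $g>131$ and $0\le\varepsilon\le1/100$. For every component $E$ of $\Theta$ we have
\[
a_E-1-\frac{\varepsilon}{2}\,y_E\ \ge\ -3000\,\varepsilon\,v_E-6\,v'_E .
\]
\end{prop}
\begin{proof}
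By lemma \ref{lem:age}, the left-hand side is at least $a_E-1-41\varepsilon a_E-48\varepsilon v_E$. This settles the case $a_E\ge2$. If $a_E<2$, then $v_E\ge1/30$, and the left-hand side is at least $a_E-1-2508\,\varepsilon v_E$.

It remains to show that $a_E-1\ge-6v'_E$. The number $a_E$ is the Reid--Tai sum of $\gamma$ on $\Omega_{[C_0]}$ with respect to $\zeta$. By \cite[Theorem 2]{HM82}, for $g\ge4$ this sum is at least $1$, unless $\gamma$ is the identity outside a single smooth or nodal elliptic tail. In the exceptional case we have $m\le6$, and the node at which the tail is attached gives $v'_E\ge1/6$.
\end{proof}

\section{The canonical class and main theorem}

We keep the notation of section 5 and put $\varepsilon:=r/(g-1)$. We fix a generically finite surjection $\tau:T\to\widetilde V$ from a smooth projective variety over which the generic curve extends to a stable family $X\to T$. Pushing forward by $\tau$ preserves pseudo-effectivity, so theorem \ref{thm:slope} also holds on $\widetilde V$.

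\begin{prop}\label{prop:canonical}
On $\widetilde V$ we have
\[
K_{\widetilde V}\ \succeq\ 13\lambda-2\delta-\varepsilon\kappa+\sum_{E\subseteq\Theta}\Big(a_E-1-\frac\varepsilon2\,y_E\Big)E .
\]
\end{prop}
\begin{proof}
Let $\mathcal N\subset\mathcal W$ be the kernel of the restriction of forms. It has rank $r$. By lemma \ref{lem:W}\,(b), the quotient $\mathcal W/\mathcal N$ is, in codimension one, a subsheaf of full rank of $\Omega^1_{\widetilde V}(\log\Theta)$. Together with lemma \ref{lem:W}\,(a) this gives
\begin{equation}\label{eq:adjunction}
K_{\widetilde V}\ \succeq\ 13\lambda-2\delta+\sum_{E\subseteq\Theta}(a_E-1)E-c_1(\mathcal N).
\end{equation}

To bound $c_1(\mathcal N)$, let $w_1,\dots,w_r\in W$ be a basis of the generic fiber of $\mathcal N$. Let $\sum n_EE$ be the divisor of the rational section $w_1\wedge\dots\wedge w_r$ of $\det\mathcal N$. On $X^r$, with projections $\mathrm{pr}_j$, consider
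\[
s:=\det\big(\mathrm{pr}_j^*w_i\big)_{1\le i,j\le r}.
\]
This is a rational section of $\omega_1^2\otimes\dots\otimes\omega_r^2$ without poles on the generic fiber. It is non-zero because the $w_i$ are linearly independent.

Let $E'\subset T$ be a prime divisor which dominates $E$, with ramification index $e'$. Near the generic point of $E$, the section $s$ is the product of a function of order $n_E$ and the analogous determinant formed with a local basis of $\mathcal N$. By lemma \ref{lem:W}\,(c) we obtain
\[
\ord_{Y_1\times\dots\times Y_r}(s)\ \ge\ e'\big(n_E-\#\{j: Y_j\text{ is moved}\}\big).
\]
Averaging with the weights of \ref{para:average} gives
\[
o_{E'}(s)\ \ge\ e'\Big(n_E-\frac{r\,y_E}{2g-2}\Big)=e'\Big(n_E-\frac\varepsilon2\,y_E\Big).
\]
Now we apply lemma \ref{lem:average} to $s$, push forward by $\tau$, and divide by $\deg\tau$. The divisors contracted by $\tau$ disappear, and we find
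\[
\varepsilon\kappa+\frac\varepsilon2\sum_{E\subseteq\Theta}y_EE\ \succeq\ c_1(\mathcal N).
\]
Substituting this into \eqref{eq:adjunction} proves the proposition.
\end{proof}

\begin{thm}\label{thm:main}
Let $V\subset M_g$ be an irreducible subvariety of codimension $r$ with $1\le r\le10^{-5}g$. Then $K_{\widetilde V}\succeq\frac12\lambda$. In particular, $V$ is of general type.
\end{thm}
\begin{proof}
We have $g\ge10^5$ and $\varepsilon\le1.1\cdot10^{-5}$. Recall that the $\delta_i$ are effective on $\widetilde V$, so that $12\lambda\succeq\kappa$. Propositions \ref{prop:aut} and \ref{prop:canonical} give
\begin{equation}\label{eq:first}
K_{\widetilde V}\ \succeq\ (13-12\varepsilon)\lambda-(2+3000\,\varepsilon)\delta-6\delta_1\ \succeq\ 12.99\,\lambda-2.04\,(\delta_0+5\delta_+).
\end{equation}
By lemma \ref{lem:sard} we may apply theorem \ref{thm:slope} with $t=r$. Since $6/k\le12\varepsilon$ and $(32r+3)/(g-1)\le35\varepsilon$, it yields
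\begin{equation}\label{eq:second}
6.01\,\lambda\ \succeq\ (6+432\,\varepsilon)\lambda\ \succeq\ \delta_0+5\delta_+ .
\end{equation}
As $12.99-2.04\cdot6.01>\frac12$, the inequalities \eqref{eq:first} and \eqref{eq:second} imply $K_{\widetilde V}\succeq\frac12\lambda$. The class $\lambda$ is big on $\widetilde V$, and hence so is $K_{\widetilde V}$.
\end{proof}

\section{Applications}

\begin{para}{\it Brill--Noether loci and Severi varieties.}
Let $M^s_{g,d}\subseteq M_g$ be the locus of curves which carry a linear series of degree $d$ and dimension $s$, and put
\[
\rho(g,s,d):=g-(s+1)(g-d+s).
\]
Suppose that $\rho(g,s,d)<0$. Then $M^s_{g,d}\ne M_g$ by the Brill--Noether theorem, and every component of $M^s_{g,d}$ has codimension at most $-\rho(g,s,d)$ by \cite{Ste98}. If $\rho(g,2,d)<0$ and $g\le\binom{d-1}{2}$, then the Severi variety of irreducible nodal plane curves of degree $d$ and genus $g$ has an image of codimension $-\rho(g,2,d)$ in $M_g$ (see \cite{Ser84}).
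\end{para}

\begin{thm}\label{thm:BN}
If $-10^{-5}g\le\rho(g,s,d)<0$, then every irreducible component of $M^s_{g,d}$ is of general type. If $-10^{-5}g\le\rho(g,2,d)<0$, then the Severi variety of plane curves of degree $d$ and genus $g$ dominates a variety of general type of dimension $3d+g-9$. In particular, it is not unirational.
\end{thm}
\begin{proof}
The codimensions just recalled lie between $1$ and $10^{-5}g$, so theorem \ref{thm:main} applies.
\end{proof}

\begin{para}{\it Curves over number fields.}
The Bombieri--Lang conjecture predicts that the rational points of a positive-dimensional variety of general type over a number field are not Zariski dense. Applied to $M_g$ alone, it places the curves over a given number field in a divisor. Theorem \ref{thm:main} gives a stronger conclusion.
\end{para}

\begin{thm}\label{thm:lang}
Assume the Bombieri--Lang conjecture. Let $K$ be a number field and $g\ge24$. Then the Zariski closure of $M_g(K)$ has codimension greater than $10^{-5}g$ in $M_g$.
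\end{thm}
\begin{proof}
Every geometric component of this closure has a dense set of $K$-rational points, and so is defined over $K$. If its codimension were at most $10^{-5}g$, it would have positive dimension. It would also be of general type, by \cite{HM82} and \cite{EH87} in codimension zero and by theorem \ref{thm:main} otherwise. This contradicts the conjecture.
\end{proof}

\section{Appendix: An intersection number}

We compute the integral which appeared in the proof of proposition \ref{prop:mult}. The notation is that of \ref{para:grass}.

\begin{lem}\label{lem:catalan}
We have $\displaystyle\int_P\sigma_1^{\rho+2}\sigma_2^{n+n'-1}=\Cat(k)$.
\end{lem}
\begin{proof}
The bundle $\mathcal F$ has rank $d-g+1$, and $c(-\mathcal F)=e^\theta$, where $\theta$ is the theta class and $\int\theta^g=g!$ (see \cite[VII.4]{ACGH85}). Let $\sigma_{i,j}$ denote the Schur polynomial of $\mathcal S^\vee$ for the partition $(i,j)$, so that $\sigma_1=\sigma_{1,0}$ and $\sigma_2=\sigma_{1,1}$. Put $l:=d-g-1$. For $a\ge b\ge1$ with $a+b=g$, the pushforward formula for Grassmann bundles (\cite[\S14.6]{Ful98}) gives
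\[
I(a,b):=\int_P\sigma_{a+l,\,b+l}
=g!\Big(\frac1{a!\,b!}-\frac1{(a+1)!\,(b-1)!}\Big)
=\frac{g!\,(a-b+1)}{(a+1)!\,b!}.
\]
Multiplication by $\sigma_2$ raises both parts of a partition by one, and $n+n'-1-l=g-k$. For $g=2k-1$ our integral is therefore
\[
I(k,k-1)=\frac{2\,(2k-1)!}{(k+1)!\,(k-1)!}=\Cat(k).
\]
For $g=2k-2$ we use $\sigma_1^2=\sigma_{2,0}+\sigma_{1,1}$ and obtain
\[
I(k,k-2)+I(k-1,k-1)=\frac{(2k-2)!\,\big(3(k-1)+(k+1)\big)}{(k+1)!\,(k-1)!}=\Cat(k).\qedhere
\]
\end{proof}

\end{document}
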